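\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cx}{cx}

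\begin{document}

\title[Lagrangians of bounded volume]{Persistence and finiteness for Lagrangians of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lagrangian submanifold, volume, finiteness theorem, persistence module, microlocal sheaf}
\subjclass[2020]{53D12 (Primary); 55N31, 35A27, 55P62, 57R55 (Secondary)}

\begin{abstract}
We show that the volume of a Lagrangian submanifold restricts its topology, with no assumption on curvature. In a closed symplectic manifold with rational symplectic class, the simply connected spin Lagrangians of dimension $n\neq4$ and volume at most $V$ fall into finitely many diffeomorphism types. For arbitrary fundamental groups there are finitely many integral cohomology rings, provided the periods lie in a fixed discrete group. The same holds for Legendrians without short Reeb chords and for exact Lagrangian immersions with a fixed action gap.
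\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves a finiteness theorem for Lagrangian submanifolds in which the only Riemannian bound is on the volume. The full statement is Theorem~\ref{thm:main}. Its simplest case is the following.

\begin{quote}
\emph{Let $(X^{2n},\omega)$ be a closed symplectic manifold with $[\omega]\in H^2(X;\Q)$ and $n\neq4$, and fix any Riemannian metric on $X$. For every $V$, the closed simply connected spin Lagrangian submanifolds of $X$ of volume at most $V$ fall into finitely many diffeomorphism types.}
\end{quote}

Nothing of this kind holds for general submanifolds, because any amount of topology can be hidden in a small ball at almost no cost in volume. Cheeger's finiteness theorem \cite{Che}, and the finiteness theorem of Chass\'e for Lagrangians \cite{Cha}, exclude this by bounding the curvature. Here the curvature is free, and it is symplectic rigidity that excludes hidden topology.

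Our starting point is the work of Biran, Cornea and Zhang on persistence $K$-theory \cite{BCZ}. They observe that the persistence module of endomorphisms of an embedded exact Lagrangian $L$ is concentrated at action zero, so that the self-pairing of its $K$-class is the constant $\pm\chi(L)$. They then use action gaps and counts of bars in iterated cones to separate embedded Lagrangians from immersed ones. This raises the question of how much of the topology of $L$, beyond its Euler characteristic, is controlled by a bounded amount of persistence data. We will see that the integral cohomology ring is controlled up to finite ambiguity, and so is the diffeomorphism type in the simply connected case.

\medskip

Section~\ref{sec:alg} is algebraic. We define the \emph{complexity} $\cx(Y)$ of a space $Y$. It is the least number of generators of a multi-filtered chain complex whose endomorphism algebra contains the cochain algebra of $Y$ as a bimodule retract. A bound on $\cx(Y)$ immediately bounds the Betti numbers. It does not bound the integer entries of the differential, so it seems at first to say nothing about torsion or products. Theorem~\ref{thm:alg} shows nevertheless that spaces of bounded dimension and complexity have only finitely many integral cochain algebras, up to any prescribed arity. The reason is that the retraction forces every deformation of the cochain algebra to be trivial. Finiteness theorems for arithmetic groups then apply.

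\medskip

In Section~\ref{sec:htpy} we prove the result in homotopy theory that is needed to pass from cochain algebras to homotopy types.

\medskip

Section~\ref{sec:vol} contains the symplectic input, which is the inequality
\begin{equation}\label{eq:intro}
\cx(L)\leq C\Vol(L)
\end{equation}
of Theorem~\ref{thm:vol}. We thicken $L$ to an exact immersion in Euclidean space, associate to this immersion a sheaf, and view the sheaf as a persistence module in several parameters. Its restriction to a well placed grid needs at most $C\Vol(L)$ generators. If the mesh of the grid is small compared to the action gap, this restriction still remembers the cochains of $L$. Only a small window of actions is used, so no unobstructedness assumption is needed.

\medskip

In Section~\ref{sec:app} we deduce the finiteness theorem, and we give examples concerning its hypotheses.

\section{Prerequisites}

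We fix conventions and state the known results that will be used.

\subsection{Three classes of submanifolds}
Throughout, $L$ is a closed connected manifold, and \emph{spin} means orientable with $w_2=0$. Ambient manifolds carry arbitrary fixed Riemannian metrics. The volume of an immersion is the volume of the induced metric. The letter $C$ denotes constants that depend on the ambient data but not on $L$.

Let $(W,d\lambda)$ be an exact symplectic manifold and let $i:L\to W$ be a Lagrangian immersion with $i^*\lambda=dh$. We say that $i$ has \emph{gap at least $\epsilon$} if
\[
|h(p)-h(q)|\geq\epsilon\quad\text{whenever } p\neq q \text{ and } i(p)=i(q).
\]
This condition is unchanged if an exact form is added to $\lambda$. Embeddings satisfy it for every $\epsilon$.

\begin{dfn}\label{dfn:class}
An \emph{admissible class} $\LL$ is one of the following.
\begin{itemize}
\item[(a)] Given a closed symplectic manifold $(X,\omega)$ and $\hbar>0$: the spin Lagrangian submanifolds $L\subset X$ with $\omega(H_2(X,L;\Z))\subset\hbar\Z$.
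\item[(b)] Given a closed manifold $X$ with a contact form $\alpha$, and $\epsilon>0$: the spin Legendrian submanifolds with no Reeb chord of length less than $\epsilon$.
\item[(c)] Given a compact domain $X$ in an exact symplectic manifold $(W,d\lambda)$, and $\epsilon>0$: the exact Lagrangian immersions of spin manifolds into $X$ with gap at least $\epsilon$.
\end{itemize}
\end{dfn}

No convexity is required in (c), and there is no condition on Chern or Maslov classes.

\subsection{$A_\infty$-algebras and Hochschild cochains}\label{ss:ainf}
Let $R=\Z[u^{\pm1}]$ with $\deg u=2$. A dg $R$-module is the same as a $\Z/2$-graded complex of abelian groups.

Let $A$ be a $\Z$-graded free abelian group of finite rank. Put $B=A[1]$ and $TB=\bigoplus_{k\geq0}B^{\otimes k}$. An element $\phi=(\phi_0,\phi_1,\dots)$ of $CC=\Hom(TB,B)$ determines a coderivation $\hat\phi$ of $TB$. An $A_\infty$-structure is an element $m\in CC$ of degree one with $m_0=0$ and $m\hat m=0$. The Hochschild differential is
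\[
\partial\phi=m\hat\phi-(-1)^{|\phi|}\phi\hat m .
\]
We call $(A,m)$ a \emph{model} of a finite complex $Y$ if it is $A_\infty$-quasi-isomorphic to $C^*(Y;\Z)$.

An \emph{$A_r$-morphism} consists of the components of arity at most $r$ of an $A_\infty$-morphism, subject to the equations of arity at most $r$. Two spaces have the same \emph{$A_r$-type} if they have $A_r$-isomorphic models. For $r\geq2$ their integral cohomology rings are then isomorphic.

Let $\E$ be a $\Z/2$-graded ring, and let $\star$ be the convolution product on $CC(\E)=\Hom(TB,\E)$. An odd element $f\in CC(\E)$ with
\[
f\hat m+f\star f=0
\]
is the same as an odd element $f_0\in\E$ of square zero together with a $\Z/2$-graded $A_\infty$-morphism $A\to(\E,[f_0,-])$. The Hochschild differential with coefficients in $\E$, and the map $\iota:CC\to CC(\E)$ induced by the bimodule map $A\to\E$, are
\[
\partial'g=[f,g]_\star-(-1)^{|g|}g\hat m,\qquad \iota\phi=f\hat\phi .
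\]
They satisfy $\partial'\iota=-\iota\partial$.

None of these maps lowers the arity. The same is true of the maps induced on Hochschild cochains by $A_\infty$-bimodule morphisms and by their homotopies. All of them therefore descend to the quotients $CC_r$ and $CC_r(\E)$ by the cochains of arity greater than $r$. On these quotients, $\partial$, $\partial'$ and $\iota$ depend only on the $m_k$ and $f_k$ with $k\leq r+1$.

\subsection{Sheaves and persistence modules}\label{ss:sheaves}
We use sheaves with values in the derived $\infty$-category of dg $R$-modules. For the extension of the theory of \cite{KS} to such coefficients see \cite{RS} and \cite[\S2]{KL}. All sections and morphism complexes are derived.

Write $(x,t)$ for points of $\R^{N+1}=\R^N\times\R$, and identify $J^1\R^N$ with an open subset of the cosphere bundle $S^*\R^{N+1}$ by $(x,y,t)\mapsto(x,t;dt-y\,dx)$. Let $T_c$ be the translation by $c$ in $t$, acting on sets and on sheaves. A sheaf is \emph{simple} along a smooth Legendrian if its microstalks there are shifts of $R$. Let $\La\subset J^1\R^N$ be a closed Legendrian submanifold.

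\begin{itemize}
\item[(S1)] A compactly supported contact isotopy of $S^*\R^{N+1}$ induces an autoequivalence of the category of sheaves, which moves the microsupport $SS^\infty$ by the isotopy. It preserves simplicity and compactness of supports \cite{GKS}.

\item[(S2)] The microsheaves on $\La$ form a twisted version of the category of local systems. The twisting is classified by a composition
\[
\La\to U/O\to B\Pic(\Z)\to B\Pic(R).
\]
The first map is the stable Gauss map, and the second sends a generator of $\pi_1(U/O)$ to the shift by one. See \cite[Part 10]{Gui} and \cite{Jin,NS}.

\item[(S3)] For small $s>0$ there is a fully faithful \emph{doubling} functor from microsheaves on $\La$ to compactly supported sheaves with $SS^\infty\subset\La\cup T_s\La$. It takes simple objects to sheaves that are simple along both copies of $\La$. See \cite[Part 11]{Gui} and \cite{NS,KL}. (In \cite{KL} the Legendrian is subanalytic. The smooth case follows by (S1).)

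\item[(S4)] Let $\gamma$ be the closed positive orthant for some linear coordinates on $\R^{N+1}$. Consider sheaves $F$ whose microsupport consists of covectors that are non-positive on $\gamma$. For such $F$ the restriction $\Gamma(U+\gamma;F)\to\Gamma(U;F)$ is an isomorphism whenever $U$ is convex and either open or compact. Moreover,
\[
V_F(z)=\Gamma(z+\operatorname{Int}\gamma;F)
\]
defines a fully faithful functor $F\mapsto V_F$ to \emph{persistence modules}, that is, to functors on the poset $\R^{N+1}$. See \cite[Propositions 3.5.3 and 5.2.3]{KS}, and \cite{KS18,BP} for the relation to persistence.

\item[(S5)] Let $F$ be compactly supported with $SS^\infty(F)$ a closed Legendrian in $J^1\R^N$. If $SS^\infty(F)\cap T_cSS^\infty(F)=\emptyset$ for $0<c\leq\delta$, then the canonical map $F\to T_\delta F$ induces an isomorphism $\End(F)\to\Hom(F,T_\delta F)$ \cite[\S3]{Kuo}.
\end{itemize}

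\subsection{Arithmetic groups and rational homotopy}
We write $\mathbb{A}_f$ for the finite adeles of $\Q$.

\begin{itemize}
\item[(A1)] A flat affine group scheme of finite type over $\Z[1/N]$ has finitely many torsors up to isomorphism \cite[Proposition 5.1]{GMB}.

\item[(A2)] If $H$ is a linear algebraic group over $\Q$ and $K\subset H(\mathbb{A}_f)$ is a compact open subgroup, then $H(\Q)\backslash H(\mathbb{A}_f)/K$ is finite \cite[Theorem 5.1]{Bor}.

\item[(A3)] A surjective morphism of linear algebraic groups over $\Q$ takes arithmetic subgroups to arithmetic subgroups \cite[Theorem 4.1]{PR}.

\item[(A4)] Let $P$ be simply connected, with finitely generated homotopy groups that vanish in degrees at least $j$. The homotopy classes of self-equivalences of $P_\Q$ are the rational points of a linear algebraic group, which acts algebraically on $H_*(P;\Q)$. The image of the group $\Aut(P)$ of homotopy classes of self-equivalences of $P$ is arithmetic. The kernel of the action on $H_{<j}(P;\Q)$ is unipotent. See \cite[\S6 and \S10]{Sul} and \cite{Wil}.

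\item[(A5)] If two minimal $C_\infty$-algebras over $\Q$ are related by an $A_\infty$-isomorphism, then they are related by a $C_\infty$-isomorphism with the same linear part. After transporting one structure by the linear part, this is the statement of \cite[\S3]{CPRW} that $A_\infty$-isotopic $C_\infty$-structures are $C_\infty$-isotopic.
\end{itemize}

\section{Filtered complexes and the complexity of a space}\label{sec:alg}

We define complexity in \S\ref{ss:cx}. In \S\ref{ss:rigid} we prove a rigidity property over $\C$, and in \S\ref{ss:int} a lemma on integral points. The two are combined in \S\ref{ss:algfin}.

\subsection{Complexity}\label{ss:cx}
Let $I$ be a finite preordered set in which each element is declared even or odd. Let $\E(I)$ be the $\Z/2$-graded ring of integer matrices $(a_{ij})_{i,j\in I}$ with $a_{ij}=0$ unless $i\leq j$. A \emph{filtered complex of size $|I|$} is a pair $M=(I,d)$ with $d\in\E(I)$ odd and $d^2=0$. Its endomorphism algebra is the dg $R$-algebra
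\[
\End(M)=(\E(I),[d,-]).
\]
In our application each generator has a filtration level in $\R^{N+1}$, and the preorder compares these levels.

\begin{dfn}
The \emph{complexity} $\cx(Y)$ of a finite complex $Y$ is the least size of a filtered complex $M$ for which there is a morphism
\[
C^*(Y;R)\to\End(M),
\]
in the homotopy category of dg $R$-algebras, that has a left inverse in the derived category of $C^*(Y;R)$-bimodules.
\end{dfn}

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(i)] If $Y$ is a retract of $Y'$, then $\cx(Y)\leq\cx(Y')$.
\item[(ii)] The group $H^*(Y;\Z)$ is generated by $\cx(Y)^2$ elements. For every field $\mathbf{k}$ we have $\dim H^*(Y;\mathbf{k})\leq\cx(Y)^2$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), the algebra map $C^*(Y;R)\to C^*(Y';R)$ has a left inverse that is an algebra map, and hence a $C^*(Y;R)$-bimodule map. For (ii), the complex $C^*(Y;R)$ is a homotopy retract of a $\Z/2$-graded complex of free abelian groups of rank at most $\cx(Y)^2$.
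\end{proof}

The next lemma is the form in which we use the commutativity of cochains.

\begin{lem}\label{lem:sigma}
Let $(A,m)$ be a model of a finite complex. There is a degree preserving map $\sigma:B\to CC$ with $(\sigma b)_0=b$ and $\partial\sigma=\sigma m_1$.
\end{lem}

\begin{proof}
The Hochschild complex of $C^*(Y;\Z)$ computes the endomorphisms of the identity functor of the thick subcategory generated by the constant sheaf $\Z_Y$. The projection to arity zero is evaluation at $\Z_Y$. Since $\Z_Y$ is the unit for the tensor product, its endomorphisms act on the identity functor, and this action is a homotopy section of the projection. (An explicit section is given by the brace operations of \cite{GV}.)

The existence of a homotopy section is invariant under quasi-isomorphism, and $B$ is a bounded complex of free groups. So there is a chain map $\sigma':B\to CC$ whose arity zero part is $1+m_1h+hm_1$ for some $h:B\to B$. Regard $h$ as a map to $CC$ and put $\sigma=\sigma'-\partial h-hm_1$.
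\end{proof}

\subsection{Rigidity}\label{ss:rigid}
Fix $A$, $I$ and $r\geq2$, and put $\E=\E(I)$. The groups $CC_r$ and $CC_r(\E)$ are free of finite rank. Consider tuples consisting of
\begin{itemize}
\item[-] cochains $m_1,\dots,m_{r+1}$ of degree one, and odd cochains $f_0,\dots,f_{r+1}$ with values in $\E$;
\item[-] odd linear maps $\rho:CC_r(\E)\to CC_r$ and $\eta:CC_r\to CC_r$;
\item[-] a degree preserving linear map $\sigma:B\to CC_r$.
\end{itemize}
We impose the following equations, all read in arities at most $r$:
\begin{gather}
m\hat m=0,\qquad f\hat m+f\star f=0,\label{eq:mc}\\
\partial\rho=-\rho\partial',\qquad \rho\iota=1+\partial\eta+\eta\partial,\label{eq:ret}\\
(\sigma b)_0=b,\qquad \partial\sigma=\sigma m_1.\label{eq:sig}
\end{gather}
These are finitely many polynomial equations with integer coefficients. They define an affine scheme $\ZZ=\ZZ(A,I,r)$ of finite type over $\Z$.

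Let $G$ be the group scheme of degree preserving automorphisms of the coalgebra $\bigoplus_{k=1}^rB^{\otimes k}$. It acts by conjugation on the lattice $U$ of coderivations of degree one. The elements of $G(\Z)$ are the $A_r$-isomorphisms between structures on $A$. Let $\mu:\ZZ\to U$ send a tuple to $\hat m$.

\begin{prop}\label{prop:rigid}
The map $\mu$ takes each connected component of $\ZZ(\C)$ into a single $G(\C)$-orbit.
\end{prop}

\begin{proof}
Two points of a component are joined by a piecewise smooth path, so it is enough to consider a smooth path in $\ZZ(\C)$. Differentiating \eqref{eq:mc} along it gives
\[
\partial\dot m=0,\qquad \iota\dot m+\partial'\dot f=0 .
\]
The second equation uses the fact that the ring $\E$ does not vary. By \eqref{eq:ret},
\[
\dot m=\rho\iota\dot m-\partial\eta\dot m=\partial(\rho\dot f-\eta\dot m).
\]
Let $\phi$ be the component of $\rho\dot f-\eta\dot m$ of degree zero for the $\Z$-grading of $CC_r$. Both $\dot m$ and $\partial$ have degree one, so $\dot m=\partial\phi$.

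In arity zero this equation reads $m_1\phi_0=0$. By \eqref{eq:sig} we get $\partial\sigma\phi_0=0$. Thus $\psi=\phi-\sigma\phi_0$ satisfies $\psi_0=0$ and $\dot m=\partial\psi$. In other words, $\hat\psi$ is a continuous path in the Lie algebra of $G(\C)$ and
\[
\tfrac{d}{dt}\hat m=[\hat m,\hat\psi].
\]
Solve $\dot g=-\hat\psi g$ in $G(\C)$ with $g(0)=1$. Then $g^{-1}\hat mg$ is constant.
\end{proof}

\begin{rem}
Deducing rigidity from the vanishing of a Hochschild class is the classical method of Gerstenhaber and of Nijenhuis--Richardson \cite{NR}. The algebra $A$ itself is usually far from rigid. What the proposition says is that its non-trivial deformations cannot be followed by the retraction.
\end{rem}

\subsection{Integral points}\label{ss:int}
An orbit over $\C$ may contain infinitely many orbits over $\Z$, as the complexes $\Z\xrightarrow{k}\Z$ with $k\neq0$ show. This does not happen for integral points that come from a scheme mapping entirely into the orbit.

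\begin{lem}\label{lem:arith}
Let $G$ be a flat affine group scheme of finite type over $\Z$ acting linearly on a lattice $U$. Let $\ZZ$ be an affine scheme of finite type over $\Z$, and let $\mu:\ZZ\to U$ be a morphism that takes each connected component of $\ZZ(\C)$ into one $G(\C)$-orbit. Then $\mu(\ZZ(\Z))$ lies in finitely many $G(\Z)$-orbits.
\end{lem}

\begin{proof}
We may assume that $\ZZ_\Q$ is reduced and connected and that there is a point $z_0\in\ZZ(\Z)$. Then $\ZZ(\C)$ is connected. Hence $\mu$ factors over $\Q$ through the orbit $\mathcal{O}\cong G_\Q/H_\Q$ of $u_0=\mu(z_0)$, where $H$ is the stabilizer of $u_0$.

Consider the scheme
\[
\mathcal{P}=\{(z,g)\in\ZZ\times G\mid gu_0=\mu(z)\}.
\]
Over $\Q$, the map $\mathcal{P}\to\ZZ$ is a torsor under the smooth group $H$. The same is therefore true over $\Z[1/N]$ for some $N$. Each $z\in\ZZ(\Z)$ gives an $H$-torsor $\mathcal{P}_z$ over $\Z[1/N]$. If $\beta:\mathcal{P}_z\to\mathcal{P}_{z'}$ is an isomorphism, then $\beta(g)g^{-1}$ descends to an element of $G(\Z[1/N])$ that takes $\mu(z)$ to $\mu(z')$. By (A1), the set $\mu(\ZZ(\Z))$ lies in finitely many $G(\Z[1/N])$-orbits.

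Let $p$ divide $N$. The set $\mu(\ZZ(\Z_p))\subset\mathcal{O}(\Q_p)$ is compact, and the $G(\Z_p)$-orbits in $\mathcal{O}(\Q_p)$ are open. So $\mu(\ZZ(\Z))$ lies in finitely many $G(\Z_p)$-orbits.

It remains to treat the points $u$ that are equivalent to a fixed $u_1$ under both $G(\Q)$ and $G(\widehat\Z)$. Write $u=gu_1=ku_1$ with $g\in G(\Q)$ and $k\in G(\widehat\Z)$. Then $g^{-1}k\in H_1(\mathbb{A}_f)$, where $H_1$ is the stabilizer of $u_1$. Suppose that $u'=g'u_1=k'u_1$ gives the same double coset, so that $g'^{-1}k'=hg^{-1}kl$ with $h\in H_1(\Q)$ and $l\in H_1(\widehat\Z)$. Then
\[
g'hg^{-1}=k'l^{-1}k^{-1}\in G(\Q)\cap G(\widehat\Z)=G(\Z),
\]
and this element takes $u$ to $u'$. By (A2) there are finitely many double cosets.
\end{proof}

\subsection{Finiteness of cochain algebras}\label{ss:algfin}

\begin{thm}\label{thm:alg}
Fix $D$, $e$ and $r\geq2$. The finite complexes $Y$ with $\dim Y\leq e$ and $\cx(Y)\leq D$ have finitely many $A_r$-types. In particular they have finitely many integral cohomology rings.
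\end{thm}

\begin{proof}
By Lemma~\ref{lem:basic}, each group $H^i(Y;\Z)$ is generated by $D^2$ elements. So $C^*(Y;\Z)$ is chain homotopy equivalent to a free complex $A$ that lives in degrees $0,\dots,e$ and has rank at most $2(e+1)D^2$. Homotopy transfer makes $A$ a model of $Y$. There are finitely many possibilities for the graded group $A$, and for the preordered set $I$ of a filtered complex $M$ realizing $\cx(Y)$. We may thus fix both.

All the complexes involved consist of free abelian groups. Hence the morphism $C^*(Y;R)\to\End(M)$ is represented by an $A_\infty$-morphism from $A$, that is, by an element $f$ as in \S\ref{ss:ainf}. Its left inverse is represented by an $A_\infty$-bimodule morphism $\E(I)\to A\otimes R$ together with a homotopy. These induce maps $\rho$ and $\eta$ satisfying \eqref{eq:ret}. Lemma~\ref{lem:sigma} provides $\sigma$.

We have shown that the $A_r$-structure of $A$ belongs to $\mu(\ZZ(\Z))$. The theorem now follows from Proposition~\ref{prop:rigid} and Lemma~\ref{lem:arith}.
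\end{proof}

\section{From rational to integral homotopy types}\label{sec:htpy}

The result of this section is in the spirit of the classifications up to finite ambiguity of Sullivan \cite{Sul} and Kreck--Triantafillou \cite{KT}, and uses Sullivan's methods. We give a proof because we need a version in which the only lattices are those in homology.

\subsection{Unipotent orbits}

\begin{lem}\label{lem:unip}
Let $\UU$ be a unipotent group over $\Q$ acting linearly on a rational vector space, and let $\Delta\subset\UU(\Q)$ be an arithmetic subgroup preserving a lattice. Then the lattice points of any $\UU(\Q)$-orbit form finitely many $\Delta$-orbits.
\end{lem}

\begin{proof}
By (A3) we may replace $\UU$ by its image in the general linear group. Orbits of unipotent groups in affine space are closed. Apply Lemma~\ref{lem:arith}, taking for $G$ and $\ZZ$ the closures over $\Z$ of $\UU$ and of the orbit. Finally, $\Delta$ has finite index in $G(\Z)$.
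\end{proof}

\subsection{Homotopy finiteness}
The \emph{lattice} in $H_*(Y;\Q)$ is the image of $H_*(Y;\Z)$.

\begin{prop}\label{prop:htpy}
Let $L_1,L_2,\dots$ be simply connected finite complexes of dimension $n$ with isomorphic integral homology groups, and let $p^{(k)}\in H^*(L_k;\Q)$ be integral classes. Suppose that there are equivalences $\psi_k:(L_1)_\Q\to(L_k)_\Q$ that identify the lattices in homology and satisfy $\psi_k^*p^{(k)}=p^{(1)}$. Then infinitely many of the pairs $(L_k,p^{(k)})$ are homotopy equivalent to each other.
\end{prop}

\begin{proof}
The hypotheses are inherited by subsequences, and we pass to subsequences without changing notation. We show by induction on $j$ that the Postnikov sections with homotopy in degrees less than $j$ may be assumed to be a fixed space $P$. For $j=2$ this space is a point.

Assume the claim for $j$, and let $\ell_k:L_k\to P$ be the Postnikov maps. There are self-equivalences $\varphi_k$ of $P_\Q$ with $\varphi_k\ell_1=\ell_k\psi_k$. We are free to compose $\ell_k$ with an element of $\Aut(P)$, which multiplies $\varphi_k$ by that element. Let $\UU$ be the unipotent kernel in (A4).

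\smallskip\noindent\emph{Step 1: we may assume $\varphi_k\in\UU(\Q)$.} Since $H_{<j}(P)=H_{<j}(L_k)$, each $\varphi_k$ preserves the lattice in $H_{<j}(P;\Q)$. By (A3) and (A4), the image of $\Aut(P)$ in $GL(H_{<j}(P;\Q))$ has finite index in the group of lattice preserving automorphisms induced by self-equivalences of $P_\Q$. After passing to a subsequence and changing the $\ell_k$, all the $\varphi_k$ act in the same way on $H_{<j}(P;\Q)$. Taking the first member of the subsequence as the new $L_1$, we obtain $\varphi_k\in\UU(\Q)$.

\smallskip\noindent\emph{Step 2: the next section.} Put $\pi=\pi_j(L_k)=H_{j+1}(P,L_k)$. There is an exact sequence of finitely generated groups
\[
H_{j+1}(L_k)\xrightarrow{\ b_k\ }H_{j+1}(P)\xrightarrow{\ \kappa_k\ }\pi\longrightarrow H_j(L_k).
\]
Rationally, $b_k\circ(\psi_k)_*=(\varphi_k)_*\circ b_1$. These maps are lattice points of a single $\UU(\Q)$-orbit in $\Hom(H_{j+1}(L_1;\Q),H_{j+1}(P;\Q))$. By Lemma~\ref{lem:unip} we may assume that they coincide. Then the image of $b_k$ is fixed modulo torsion, so we may assume that it is fixed.

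The rank of $\pi$ does not depend on $k$, and the cokernel of $\kappa_k$ is a subgroup of $H_j(L_k)$. So this cokernel has finitely many isomorphism types. Ext groups of finitely generated abelian groups are finite. It follows that there are finitely many possibilities for $(\pi,\kappa_k)$ up to isomorphism.

The $k$-invariant in $H^{j+1}(P;\pi)$ induces $\kappa_k$, and it is determined by $\kappa_k$ up to the finite group $\operatorname{Ext}(H_j(P),\pi)$. Hence the next Postnikov section has finitely many homotopy types. This completes the induction.

\smallskip\noindent\emph{Step 3: conclusion.} Take $j=n+2$ and apply Step 1. The classes $p^{(k)}$ become lattice points of one $\UU(\Q)$-orbit in $H^{\leq n}(P;\Q)$. By Lemma~\ref{lem:unip} we may assume that they coincide. Since $\dim L_1=n$, the map $\ell_1$ lifts through $\ell_k$. The lift $L_1\to L_k$ is a homology isomorphism, hence a homotopy equivalence, and it pulls $p^{(k)}$ back to $p^{(1)}$.
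\end{proof}

\section{Volume bounds complexity}\label{sec:vol}

\subsection{Main estimate}
We will need \eqref{eq:intro} also for certain bundles over $L$. If $E\to X$ is a fibre bundle, we write $E_L$ for its pullback to $L$.

\begin{thm}\label{thm:vol}
Let $\LL$ be an admissible class with ambient space $X$. Let $E\to X$ be a smooth fibre bundle with closed connected fibres whose vertical tangent bundle is spin. There is a constant $C$ such that
\[
\cx(E_L)\leq C\Vol(L)\quad\text{for all } L\in\LL .
\]
In particular, taking $E=X$, we have $\cx(L)\leq C\Vol(L)$.
\end{thm}

We treat immersions in Euclidean space in \S\ref{ss:euclid}, and reduce the theorem to that case in \S\ref{ss:exact} and \S\ref{ss:closed}.

\subsection{Immersions in Euclidean space}\label{ss:euclid}

\begin{prop}\label{prop:euclid}
Let $K\subset T^*\R^N$ be compact and let $\epsilon>0$. There is a constant $C$ such that $\cx(L)\leq C\Vol(L)$ for every exact Lagrangian immersion of a spin manifold $L$ into $K$ with gap at least $\epsilon$.
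\end{prop}

\begin{proof}
Let $h$ be a primitive of $y\,dx$ on $L$, and let $\La\subset J^1\R^N$ be the Legendrian lift $t=h$. It is embedded, and $\La\cap T_c\La=\emptyset$ for $0<c<\epsilon$. Put $\delta=\epsilon/4$.

\smallskip\noindent\emph{Step 1: a sheaf.} We first check that the twisting in (S2) is trivial. As $L$ is orientable, its Gauss map lifts to $U/SO$. The map $U/SO\to B\Pic(\Z)$ lifts to the double cover of $B\Pic(\Z)$, which is $S^1\times K(\Z/2,2)$. The group $H^2(U/SO;\Z/2)$ is generated by $w_2$, so the second component is null-homotopic on $L$. Hence the twisting factors through the circle corresponding to the shift by two. This circle is null-homotopic in $B\Pic(R)$, because $R[2]\cong R$.

There is therefore a simple microsheaf on $\La$ with endomorphism algebra $C^*(L;R)$. Apply the doubling functor (S3). The sets $\La\cup T_s\La$ with $0<s<\epsilon$ form an isotopy of embedded Legendrians. By (S1) we obtain a compactly supported sheaf $F$, simple along its microsupport, with
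\[
SS^\infty(F)=\La\cup T_{\epsilon/2}\La,\qquad\End(F)\simeq C^*(L;R).
\]
This Legendrian has no chord of length less than $\epsilon/2$. By (S5),
\begin{equation}\label{eq:persist}
\End(F)\xrightarrow{\ \simeq\ }\Hom(F,T_\delta F).
\end{equation}

\smallskip\noindent\emph{Step 2: a persistence module.} Choose vectors $v_0,\dots,v_N$ that span $\R^N$ and have sum zero, and put
\[
e_j=v_j-\tfrac{1}{N+1}\,\partial_t .
\]
We take the $v_j$ so short that $(dt-y\,dx)(e_j)<0$ for all $j$ and all $(x,y)\in K$. Use the $e_j$ as a basis of $\R^{N+1}$. Then (S4) applies to $F$ and to its translates. Write $V=V_F$ and $\one=\sum e_j=-\partial_t$. We have $V_{T_\delta F}(z)=V(z+\delta\one)$, and the canonical map $F\to T_\delta F$ corresponds to the structure maps of $V$.

Let $\Pi=a+\delta\Z^{N+1}$ be a grid and let $M$ be the restriction of $V$ to $\Pi$. For $z\in\R^{N+1}$ let $\lceil z\rceil$ be the least point of $\Pi$ that is greater than or equal to $z$. The inequalities $z\leq\lceil z\rceil\leq z+\delta\one$ give morphisms
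\[
V\longrightarrow M\circ\lceil\,\cdot\,\rceil\longrightarrow V(\,\cdot+\delta\one),
\]
which are natural in $V$. We obtain maps
\[
\End(V)\to\End(M)\to\End(M\circ\lceil\,\cdot\,\rceil)\to\Hom\bigl(V,V(\,\cdot+\delta\one)\bigr).
\]
The first two are maps of algebras. The third is a map of $\End(V)$-bimodules, by naturality. By (S4) the composition is the isomorphism \eqref{eq:persist}. Thus the algebra map $C^*(L;R)\to\End(M)$ has a left inverse as a map of bimodules.

It remains to choose $a$ so that $M$ is represented by a small filtered complex.

\smallskip\noindent\emph{Step 3: the choice of grid.} Call a line parallel to $e_0$ a \emph{column}. Columns are parametrized by $w\in\R^N$. Let
\[
q:\La\cup T_{\epsilon/2}\La\to\R^N
\]
send a point to the column through its front projection, and put $k(w)=\#q^{-1}(w)$. Since $dh=y\,dx$ and $y$ is bounded, the differential of $q$ is bounded in the induced metric of $L$ by a constant that depends only on $K$. The area formula gives $\int k(w)\,dw\leq C\Vol(L)$.

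Almost every $w$ is a regular value of $q$. Such a column meets the front transversally, along smooth sheets. Two smooth sheets through the same point have different tangent planes, since the Legendrian is embedded, so they meet in codimension two. Hence almost every column crosses the sheets one at a time.

Averaging over $a$, we find a grid $\Pi$ that is disjoint from the front, whose columns have the generic properties above, and for which
\begin{equation}\label{eq:crofton}
\sum_{\text{columns $w$ of }\Pi}k(w)\leq C\delta^{-N}\Vol(L).
\end{equation}

\smallskip\noindent\emph{Step 4: counting generators.} The sheaf $F$ is constant near each $z\in\Pi$. By (S4), both restriction maps in
\[
F_z\longleftarrow\Gamma(z+\gamma;F)\longrightarrow M(z)
\]
are isomorphisms. In particular $M$ has finite support. The left map factors through the sections on the ray $z+\R_{\geq0}e_0$. So, along a column, $M$ is the one-parameter persistence module of the restriction of $F$ to that column. This module vanishes for very negative values of the parameter. As $F$ is simple, the cone of the structure map across each crossing with the front is a shift of $R$.

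For $z\in\Pi$, let $J_z$ be the module that equals $R$ on the ray $z+\delta\Z_{\geq0}e_0$ and is zero elsewhere. We have shown that the column $w$ of $M$, extended by zero, is an iterated cone of $k(w)$ shifts of modules $J_z$. Listing the non-zero columns in an order compatible with the partial order of $\R^N$ shows that $M$ is an iterated cone of its columns.

Let $P_z$ be the free module that equals $R$ on $\{z'\geq z\}$. The Koszul complex in the directions $e_1,\dots,e_N$ resolves $J_z$ by $2^N$ free modules. Hence $M$ is an iterated cone of
\[
D=2^N\sum_wk(w)
\]
shifts of free modules. Now $\Hom(P_z,P_{z'})$ is $R$ if $z'\leq z$ and is zero otherwise. So such an iterated cone is a filtered complex of size $D$ in the sense of \S\ref{ss:cx}, and the algebra defined there computes $\End(M)$. By \eqref{eq:crofton}, we conclude that $\cx(L)\leq D\leq C\Vol(L)$.
\end{proof}

\begin{rem}
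(a) Equation \eqref{eq:persist} is a local version, in a window of actions, of the property of embedded Lagrangians used in \cite[\S8]{BCZ}.

(b) Step 3 is a Crofton argument of the type used by \c{C}ineli, Ginzburg and G\"urel \cite{CGG} to bound numbers of bars by volume. The approximation of Lagrangians by iterated cones of standard objects is studied in \cite{ABC} and \cite{GVZ}. What we need in addition is that the approximation retains the multiplicative structure, in the form of a bimodule retraction over the integers.
\end{rem}

\subsection{Exact symplectic manifolds}\label{ss:exact}
In this subsection we prove Theorem~\ref{thm:vol} in case (c). We embed the ambient manifold in a large Euclidean space and thicken the Lagrangians in the normal directions. The idea comes from the work of Shende \cite{She} and Nadler--Shende \cite{NS}. We arrange the construction so that the thickened Lagrangians are closed and spin, and retract to the original ones.

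Bundles over the compact domain $X$ extend to a neighbourhood of $X$, and we may replace $W$ by this neighbourhood.

\begin{lem}\label{lem:bundle}
Let $\pi:E\to W$ be a smooth bundle with closed fibres and vertical tangent bundle $T_vE$. There is an exact symplectic manifold $W_E$, which is a neighbourhood of the zero section in $T_v^*E$, with the following properties.
\begin{itemize}
\item[(i)] As a symplectic vector bundle, $TW_E$ is the pullback of $\pi^*TW\oplus(T_vE\otimes\C)$.
\item[(ii)] If $L\to X$ is an exact Lagrangian immersion with gap at least $\epsilon$, then so is $E_L\to\pi^{-1}(X)\subset W_E$. Moreover $\Vol(E_L)\leq C\Vol(L)$.
\end{itemize}
\end{lem}

\begin{proof}
A connection on $E$ embeds $T_v^*E$ in $T^*E$. Let $\theta$ be the restriction of the tautological form, and put $\lambda_E=\pi^*\lambda+\theta$. Along the zero section, $d\lambda_E$ is the sum of $d\lambda$ on the horizontal space and of the standard form on $T_vE\oplus T_v^*E$. So it is symplectic near the zero section, and (i) holds.

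The form $\lambda_E$ pulls back to $d(h\circ\pi)$ on $E_L$, which has half the dimension of $W_E$. Two distinct points of $E_L$ with the same image lie over distinct points of $L$ with the same image. This gives the gap. The volume bound follows from the compactness of $\pi^{-1}(X)$.
\end{proof}

If $L$ and $T_vE$ are spin, then so is $E_L$. By Lemma~\ref{lem:bundle}, it is therefore enough to prove that $\cx(L)\leq C\Vol(L)$ in every class of type (c). We do this in three steps. Let $\dim W=2n$.

\smallskip\noindent\emph{Step 1: a polarization.} Choose a compatible almost complex structure on $W$, with unitary frame bundle $Fr$. Let $S$ be a closed $n$-connected manifold with a free action of $Spin(n)$, for instance a Stiefel manifold. The group $Spin(n)$ acts on $Fr$ through $SO(n)\subset U(n)$. Put
\[
E'=(Fr\times S)/Spin(n),\qquad\tau=(Fr\times S)\times_{Spin(n)}\R^n .
\]
Then $E'\to W$ is a bundle with closed connected fibres. The vector bundle $\tau$ on $E'$ is spin, and $\tau\otimes\C$ is the pullback of $TW$.

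Let $L\to X$ be a Lagrangian immersion of a spin manifold. An orthonormal frame of $TL$ is a unitary frame of $TW$, so the spin frame bundle of $L$ maps equivariantly to $Fr$. It also maps equivariantly to $S$, because $S$ is $n$-connected. Hence $L_1=E'_L\to L$ has a section.

Put $W_1=W_{E'}$, with Liouville form $\lambda_1$, and put $\tau_1=\tau\oplus T_vE'$. By Lemma~\ref{lem:bundle} we have $TW_1\cong\tau_1\otimes\C$, and the immersions $L_1$ lie in a fixed compact set $X_1\subset W_1$.

\smallskip\noindent\emph{Step 2: an embedding.} Choose an embedding $x:W_1\to\R^N$, and functions $y_j$ with $\lambda_1=\sum y_j\,dx_j$. Then $(x,y):W_1\to T^*\R^N$ is an embedding that pulls $y\,dx$ back to $\lambda_1$. If $N$ is large, its symplectic normal bundle is $\nu\otimes\C$, where $\nu$ is a Euclidean bundle such that $\tau_1\oplus\nu$ is trivial.

Choose a metric connection $\nabla$ on $\nu$. On the total space of $\nu\oplus\nu$, with fibre coordinates $(q,p)$, consider the form
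\[
\lambda_2=\lambda_1+\langle p,\nabla q\rangle .
\]
By the symplectic neighbourhood theorem, a small disc bundle in $\nu\oplus\nu$ over a neighbourhood of $X_1$ embeds symplectically in $T^*\R^N$, by a map extending $(x,y)$. This embedding is exact, since the two primitives agree on the zero section.

\smallskip\noindent\emph{Step 3: Whitney spheres.} Let $L_2$ be the unit sphere bundle of the pullback of $\nu\oplus\R$ to $L_1$. Fix a small $a>0$, independent of $L$, with $4a^2/3\leq\epsilon$. Map $L_2$ to the disc bundle by
\[
(v,s)\longmapsto(q,p)=(av,asv).
\]
On each fibre this is the Whitney immersion. From $|v|^2+s^2=1$ we get
\[
\langle p,\nabla q\rangle=a^2s\langle v,\nabla v\rangle=-a^2s^2\,ds .
\]
So $L_2$ is an exact Lagrangian immersion with primitive $h-a^2s^3/3$.

Two points of $L_2$ with the same image either have the same $s$, or have $v=0$ and $s=\pm1$. If they are distinct and lie over the same point of $L_1$, the values of the primitive differ by $2a^2/3$. If they lie over distinct points of $L_1$, the values differ by at least $\epsilon-2a^2/3$. Thus $L_2$ has gap at least $2a^2/3$. It lies in a fixed compact subset of $T^*\R^N$, and $\Vol(L_2)\leq C\Vol(L)$.

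The stable tangent bundle of $L_2$ is the pullback of $TL\oplus T_vE'\oplus\nu$. This is spin, because $TL$ and $\tau$ are spin and $\tau\oplus T_vE'\oplus\nu$ is trivial. Both $L_2\to L_1$ and $L_1\to L$ have sections, so $L$ is a retract of $L_2$. Lemma~\ref{lem:basic} and Proposition~\ref{prop:euclid} give
\[
\cx(L)\leq\cx(L_2)\leq C\Vol(L).
\]
This proves Theorem~\ref{thm:vol} in case (c).

\subsection{Contact manifolds and closed symplectic manifolds}\label{ss:closed}
We first reduce case (b) to case (c). Let $\phi^\theta$ be the Reeb flow. Fix an immersed figure eight
\[
(\theta,r):S^1\to(-\epsilon/4,\epsilon/4)\times[1,2]
\]
whose two lobes have the same area $\epsilon'>0$. For $L\in\LL$ consider the map
\[
L\times S^1\to\bigl(X\times(0,\infty),\,d(r\alpha)\bigr),\qquad(p,v)\mapsto\bigl(\phi^{\theta(v)}(p),r(v)\bigr).
\]
It is an immersion that pulls $r\alpha$ back to the exact form $r\,d\theta$. As $L$ has no short chords, its only double points come from the double point of the curve. So it has gap $\epsilon'$. It lies in $X\times[1,2]$ and its volume is at most $C\Vol(L)$.

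Pull $E$ back to $X\times[1,2]$. Its restriction to $L\times S^1$ is diffeomorphic to $E_L\times S^1$, which retracts to $E_L$. Case (c) and Lemma~\ref{lem:basic} now give $\cx(E_L)\leq C\Vol(L)$.

\medskip

Finally we reduce case (a) to case (b). If $\LL$ is not empty, then $\omega$ has periods in $\hbar\Z$. It is therefore the curvature of a connection on a principal $\R/\hbar\Z$-bundle. Over $L\in\LL$ such a connection is flat. By the assumption on periods, its holonomy vanishes on the kernel of $H_1(L)\to H_1(X)$, so it extends to a character of $H_1(X)$. After twisting by the inverse character we obtain a connection with curvature $\omega$ and trivial holonomy on $L$.

There are finitely many bundles with connection $(P_j,\alpha_j)$, and a compact set $\mathcal{B}$ in a finite dimensional space of closed $1$-forms, such that every bundle with connection of curvature $\omega$ is isomorphic to some $(P_j,\alpha_j+\beta)$ with $\beta\in\mathcal{B}$. Moving a loop by the time one flow of the symplectic vector field dual to $\beta$ changes its holonomy by $\pm\int\beta$. So, after applying a symplectomorphism from a fixed compact family, we may assume that some $\alpha_j$ has trivial holonomy on $L$. This changes $\Vol(L)$ by a bounded factor and does not change the diffeomorphism type of $E_L$.

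A horizontal lift of $L$ is then a Legendrian in the closed contact manifold $(P_j,\alpha_j)$. It has no chord of length less than $\hbar$, and its volume is at most $C\Vol(L)$. Case (b), applied to the pullback of $E$ to $P_j$, completes the proof of Theorem~\ref{thm:vol}. \qed

\section{Symplectic applications}\label{sec:app}

\subsection{The finiteness theorem}

\begin{thm}\label{thm:main}
Let $\LL$ be an admissible class of $n$-dimensional manifolds, as in Definition~\ref{dfn:class}, and let $V>0$.
\begin{itemize}
\item[(i)] There is a constant $C$ such that $\dim H^*(L;\mathbf{k})\leq C\Vol(L)^2$ for all $L\in\LL$ and all fields $\mathbf{k}$.
\item[(ii)] The members of $\LL$ of volume at most $V$ have finitely many integral cohomology rings. More precisely, they have finitely many $A_r$-types for each $r\geq2$.
\item[(iii)] The simply connected members of $\LL$ of volume at most $V$ have finitely many homeomorphism types. If $n\neq4$, they have finitely many diffeomorphism types.
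\end{itemize}
\end{thm}

\begin{cor}
Let $n\neq4$. Let $X^{2n}$ be a closed symplectic manifold with rational symplectic class, or a Liouville domain. Then the closed simply connected spin Lagrangian submanifolds of $X$ of volume at most $V$ fall into finitely many diffeomorphism types.
\end{cor}

\begin{proof}
If $L$ is simply connected, then $H_2(X)\to H_2(X,L)$ is onto. So in the closed case all these Lagrangians belong to one class of type (a). In a Liouville domain they are exact and embedded, so they belong to a class of type (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (ii) follow from Theorem~\ref{thm:vol}, Lemma~\ref{lem:basic} and Theorem~\ref{thm:alg}. In (iii), if $n\leq3$ the only closed simply connected manifolds are spheres. If $n=4$ the claim follows from (ii) and Freedman's theorem \cite{Fre}. Assume from now on that $n\geq5$.

We need to control the Pontryagin classes together with the cochain algebra. To this end we encode them in the cohomology ring of an auxiliary bundle.

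\smallskip\noindent\emph{Step 1: the auxiliary bundle.} The bundle $TL\otimes\C$ is the pullback of $TX$, or of the contact distribution in case (b). So there are fixed classes $\wp_i\in H^{4i}(X;\Z)$ that pull back to $p_i(L)$ for all $L\in\LL$. Here and below $1\leq i\leq n/4$.

By Serre's theorem, rational stable cohomotopy equals rational cohomology. Hence for every large even $a_i$ there is a smooth map
\[
X\times S^{a_i}\to S^{a_i+4i}
\]
that pulls the generator back to $N_i\,\wp_i\times s_i$. Here $N_i$ is a non-zero integer and $s_i$ generates $H^{a_i}(S^{a_i};\Z)$. Let $E_i$ be the pullback of the unit tangent bundle of $S^{a_i+4i}$. It is a sphere bundle over $X\times S^{a_i}$ with Euler class $2N_i\,\wp_i\times s_i$. As a bundle over $X$ it has $(a_i-1)$-connected closed fibres and a stably trivial vertical tangent bundle.

Let $E$ be the fibre product of the $E_i$ over $X$, and put $Y=E_L$. Let $Y_i$ be the pullback to $L$ of the product of the first $i$ factors, with $Y_0=L$. We choose the numbers $a_i$ successively, so that
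\[
a_1>2n,\qquad a_{i+1}>\dim Y_i+1 .
\]
Then $H^j(Y)=H^j(L)$ for $j\leq2n$, and $H^j(Y)=H^j(Y_i)$ for $j\leq a_i+4i$. The Gysin sequence of $Y_i\to Y_{i-1}\times S^{a_i}$ shows that $H^{a_i}(Y;\Z)=\Z s_i$ and that
\begin{equation}\label{eq:pont}
\ker\Bigl(H^{4i}(L;\Z)\xrightarrow{\ \cdot s_i\ }H^{a_i+4i}(Y;\Z)\Bigr)=\Z\cdot2N_i\,p_i(L).
\end{equation}

\smallskip\noindent\emph{Step 2: comparing two Lagrangians.} Let $L,L'\in\LL$ be simply connected, and suppose that $Y=E_L$ and $Y'=E_{L'}$ have the same $A_n$-type. An $A_n$-isomorphism of their models induces an isomorphism of integral cohomology rings. In degrees at most $n$ this is a ring isomorphism
\[
\Phi:H^*(L;\Z)\to H^*(L';\Z).
\]
By \eqref{eq:pont}, we have $\Phi(p_i(L))=\pm p_i(L')$ in rational cohomology.

We claim that $\Phi$ is induced by a rational homotopy equivalence. Give the rational cohomology of $Y$ and $Y'$ minimal $A_\infty$-structures. Give that of $L$ and $L'$ the minimal $C_\infty$-structures transferred from Sullivan's forms. An operation of arity at most $n$ lowers the total degree by at most $n-2$, and $H^j(Y')=0$ for $n<j\leq2n$. So $H^{>n}(Y')$ is an ideal for these operations. We obtain $A_n$-morphisms
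\[
H^*(L)\to H^*(Y)\to H^*(Y')\to H^*(Y')/H^{>n}(Y')\leftarrow H^*(L'),
\]
and the last one is invertible. This gives an $A_n$-isomorphism $H^*(L;\Q)\to H^*(L';\Q)$ with linear part $\Phi$.

The reduced cohomology of $L$ and $L'$ lies in degrees $2,\dots,n$. On reduced classes, the component of arity $k$ of a morphism takes values in degrees at least $k+1$, and the equation of arity $k$ takes values in degrees at least $k+2$. So our $A_n$-isomorphism restricts to the reduced cohomologies, and there it is an $A_\infty$-isomorphism. By (A5) there is a $C_\infty$-isomorphism with the same linear part. This means that the Sullivan models of $L$ and $L'$ are connected by quasi-isomorphisms of commutative algebras inducing $\Phi$. The claim follows.

\smallskip\noindent\emph{Step 3: conclusion.} Suppose that $L_1,L_2,\dots$ are simply connected members of $\LL$ of volume at most $V$, no two of which are diffeomorphic. By Theorems~\ref{thm:vol} and~\ref{thm:alg}, we may assume that the spaces $E_{L_k}$ all have the same $A_n$-type.

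By Step 2, the $L_k$ have isomorphic integral homology, and they are related by rational equivalences that identify the lattices and take each $p_i$ to $\pm p_i$. After passing to a subsequence, all the signs are $+$. By Proposition~\ref{prop:htpy}, infinitely many of the $L_k$ are related by homotopy equivalences that preserve the rational Pontryagin classes.

By the theorem of Browder and Novikov \cite{Bro,Nov}, a closed simply connected manifold of dimension at least $5$ is determined up to finitely many diffeomorphism types by its homotopy type and its rational Pontryagin classes. This is a contradiction.
\end{proof}

\begin{rem}
(a) Part (i) is close in spirit to the Crofton estimates of \cite{CGG}. Parts (ii) and (iii) go beyond estimates on ranks. For example, (ii) bounds the order of the torsion in $H_*(L;\Z)$, so an admissible class contains only finitely many lens spaces of volume at most $V$, up to diffeomorphism.

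(b) For exact or suitably monotone Lagrangians that satisfy a curvature bound and a tameness condition, Chass\'e \cite{Cha} obtains the stronger conclusion that there are finitely many Hamiltonian isotopy classes. His argument uses the $C^1$-compactness provided by these bounds, which is not available here.

(c) The theorem can be compared with Gromov's systolic finiteness results \cite{Gro}, which bound the topology of aspherical manifolds in terms of the volume and the length of the shortest non-contractible loop. In case (b) the role of this length is played by the shortest Reeb chord.

(d) The spin hypothesis is used to construct the sheaf $F$ over the integers. We do not know whether it can be removed. We also do not know whether (iii) holds for arbitrary fundamental groups. The proof gives no explicit bound on the number of types.
\end{rem}

\subsection{Examples}
We end by showing that the bounds on the volume, on the gap and on the periods are all needed.

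\begin{ex}
Let $X$ be the Milnor fibre, of complex dimension $4$, of an isolated hypersurface singularity that is not simple. Its vanishing cycles are Lagrangian spheres, and they represent infinitely many homology classes. So some class $c\in H^4(X;\Z)$ is unbounded on a sequence $S_k$ of them.

Since $X$ is homotopy equivalent to a wedge of $4$-spheres, $c$ is the Euler class of an $S^3$-bundle $E\to X$. By Lemma~\ref{lem:bundle}, the manifolds $E_{S_k}$ are embedded exact Lagrangians in a fixed compact subset of an exact symplectic manifold. They are $2$-connected and
\[
H^4(E_{S_k};\Z)=\Z/\langle c,S_k\rangle .
\]
Thus a single admissible class can contain infinitely many simply connected rational homology $7$-spheres. By Theorem~\ref{thm:main}, their volumes tend to infinity, however they are embedded as Lagrangians in that compact set.
\end{ex}

\begin{ex}
Let $Q^n$ be any closed stably parallelizable manifold. By the Gromov--Lees theorem, $Q$ has an exact Lagrangian immersion in $\C^n$, and $Q\times S^1$ has a Lagrangian embedding in $\C^{n+1}$ \cite{ALP}. After rescaling, these lie in a small ball and have arbitrarily small volume. So the theorem fails in case (c) without a lower bound on the gap, and parts (i) and (ii) fail in case (a) without the condition on periods.
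\end{ex}

\begin{thebibliography}{CPRW}

\bibitem[ABC]{ABC} G.~Ambrosioni, P.~Biran and O.~Cornea, \emph{Approximability for Lagrangian submanifolds}, arXiv:2601.12506.

\bibitem[ALP]{ALP} M.~Audin, F.~Lalonde and L.~Polterovich, \emph{Symplectic rigidity: Lagrangian submanifolds}, in Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem[BP]{BP} N.~Berkouk and F.~Petit, \emph{Ephemeral persistence modules and distance comparison}, Algebr. Geom. Topol. 21 (2021).

\bibitem[BCZ]{BCZ} P.~Biran, O.~Cornea and J.~Zhang, \emph{Persistence K-theory}, arXiv:2305.01370.

\bibitem[Bor]{Bor} A.~Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. IH\'ES 16 (1963).

\bibitem[Bro]{Bro} W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.

\bibitem[CPRW]{CPRW} R.~Campos, D.~Petersen, D.~Robert-Nicoud and F.~Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. 233 (2024).

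\bibitem[Cha]{Cha} J.-P.~Chass\'e, \emph{Lagrangian metric geometry with Riemannian bounds}, arXiv:2405.19144.

\bibitem[Che]{Che} J.~Cheeger, \emph{Finiteness theorems for Riemannian manifolds}, Amer. J. Math. 92 (1970).

\bibitem[CGG]{CGG} E.~\c{C}ineli, V.~Ginzburg and B.~G\"urel, \emph{Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective}, Math. Z. 308 (2024).

\bibitem[Fre]{Fre} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[GV]{GV} M.~Gerstenhaber and A.~Voronov, \emph{Homotopy $G$-algebras and moduli space operad}, Int. Math. Res. Not. (1995).

\bibitem[GMB]{GMB} P.~Gille and L.~Moret-Bailly, \emph{Actions alg\'ebriques de groupes arithm\'etiques}, in Torsors, \'etale homotopy and applications to rational points, London Math. Soc. Lecture Note Ser. 405, 2013.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

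\bibitem[Gui]{Gui} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[GKS]{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem[GVZ]{GVZ} S.~Guillermou, C.~Viterbo and B.~Zhang, \emph{Density of fibers for the filtered Fukaya category of $T^*N$}, preprint, 2026.

\bibitem[Jin]{Jin} X.~Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.

\bibitem[KS90]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KS18]{KS18} M.~Kashiwara and P.~Schapira, \emph{Persistent homology and microlocal sheaf theory}, J. Appl. Comput. Topol. 2 (2018).

\bibitem[KT]{KT} M.~Kreck and G.~Triantafillou, \emph{On the classification of manifolds up to finite ambiguity}, Canad. J. Math. 43 (1991).

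\bibitem[Kuo]{Kuo} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem[KL]{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem[NS]{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem[NR]{NR} A.~Nijenhuis and R.~Richardson, \emph{Cohomology and deformations in graded Lie algebras}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem[Nov]{Nov} S.~Novikov, \emph{Homotopically equivalent smooth manifolds I}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964).

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RS]{RS} M.~Robalo and P.~Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[She]{She} V.~Shende, \emph{Microlocal category for Weinstein manifolds via the h-principle}, Publ. Res. Inst. Math. Sci. 57 (2021).

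\bibitem[Sul]{Sul} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).

\bibitem[Wil]{Wil} C.~Wilkerson, \emph{Applications of minimal simplicial groups}, Topology 15 (1976).

\end{thebibliography}

\end{document}
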